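\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\SQE}{\mathsf{SQ^E}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
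\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Delta square positivity for all Delta operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a product of Schur functions of positive degrees $d_1,\dots,d_\ell$, and let $g=\gcd(n,d_1,\dots,d_\ell)$. We prove that $\frac{[g]_q[b]_t}{[n]_q[n]_t}\Delta_f\omega(p_n)$ is Schur positive for every $b\in\{n,d_1,\dots,d_\ell\}$, and that the factor $[g]_q$ is optimal. For $f=h_me_{n-k}$ and $b=n-k$ this is the symmetric function in the generalized Delta square conjecture of D'Adderio, Iraci and Vanden Wyngaerd, divided by $[n]_q/[g]_q$. When $g=1$ we show that $[b]_t$ can be dropped too, and that the quotient is the character of a $GL_2\times\Sym_n$-module. As a consequence we sharpen the Schr\"oder case of that conjecture. The proof uses Koszul complexes of logarithmic forms; the structure theorem on which they rest is proved in the appendix.
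\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Loehr and Warrington \cite{LW} predicted, and Sergel \cite{Ser} proved, that $\nabla\omega(p_n)$ enumerates labelled square paths. In \cite{DIV}, D'Adderio, Iraci and Vanden Wyngaerd combined this statement with the Delta conjecture of \cite{HRW}. Their \emph{generalized Delta square conjecture} identifies
\begin{equation}\label{eq:square}
\frac{[n-k]_t}{[n]_t}\Delta_{h_m}\Delta_{e_{n-k}}\omega(p_n)
\end{equation}
with an enumerator of decorated partially labelled square paths. Their main theorem is the Schr\"oder case, which extends a theorem of Can and Loehr \cite{CL}. The enumerator is a positive sum of LLT polynomials, so the conjecture contains a positivity statement. This is far from evident in \eqref{eq:square}, where $\omega(p_n)$ is an alternating sum of hooks and the prefactor is not a polynomial.

\medskip

Much has happened since. The case $k=0$ was proved in \cite{DIV2}, and the Dyck path analogues in \cite{DM,BHMPS}. A valley version of the square formula was reduced in \cite{IV} to a refined valley Delta conjecture; for the recent proofs of the Theta and valley Delta conjectures see \cite{DIIP,II,BGLQZ}. Qiu and Zhang \cite{QZ} proved a rectangular square paths theorem, and a version of the Delta square conjecture with decorated falls. In these formulas $\omega(p_n)$ is acted on by $\Delta_{h_m}\Delta_{e_{n-k}}$, or by powers and rational analogues of $\nabla$.

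\medskip

Here we show that the positivity of \eqref{eq:square} holds for all Delta operators indexed by Schur functions, and with a smaller prefactor. If $f$ is a product of Schur functions of positive degrees $d_1,\dots,d_\ell$ and $g=\gcd(n,d_1,\dots,d_\ell)$, then
\[
\frac{[g]_q[b]_t}{[n]_q[n]_t}\,\Delta_f\,\omega(p_n)\quad\text{is Schur positive for every } b\in\{n,d_1,\dots,d_\ell\}.
\]
If $g=1$ one can also take $b=1$. To our knowledge these statements are new even for $f=h_me_{n-k}$, and even for the Schr\"oder polynomials of \cite{DIV}. The closest earlier result is the one-parameter theorem that $\frac{[\gcd(m,n)]_q}{[m]_q}e_n[X[m]_q]$ is Schur positive, due to Haiman \cite{H94} in the coprime case and to Garsia, Leven, Wallach and Xin \cite{GLWX} in general.

The smallest conceivable numerator is $[g]_q[g]_t$. Our factor in $q$ is therefore always optimal, and the whole prefactor is optimal when $g\in\{1,n,d_1,\dots,d_\ell\}$. In the remaining cases we do not know whether $b=g$ is allowed. Our results concern positivity and divisibility: we do not address the monomial expansion of \eqref{eq:square}.

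\medskip

We realize $\Delta_f\omega(p_n)$ as an Euler characteristic on Haiman's isospectral Hilbert scheme \cite{H01,H02}, filter the resulting module, and put on each piece a differential with only top cohomology. Several ingredients have precedents. Our modules generalize ideals studied by Gorsky and Hogancamp \cite{GH}. Filtering by monomials in one set of variables is an idea of Carlsson and Oblomkov \cite{CO}; compare also \cite{CM}. Complexes of logarithmic forms of this kind go back to Solomon and Terao \cite{ST}. The main new device is a differential that depends on a root of a polynomial of degree $g$.

\medskip

Section~\ref{sec:main} contains the statements. In Section~\ref{sec:SF} we collect background and introduce the modules, and in Section~\ref{sec:walks} we describe their leading terms. Section~\ref{sec:koszul} proves the main theorem, Section~\ref{sec:coprime} treats the coprime case, and Section~\ref{sec:schroeder} the Schr\"oder case. Section~\ref{sec:open} records what is left open. The Appendix proves the structure theorem stated in Section~\ref{sec:walks}.

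\section{The Delta square positivity theorem}\label{sec:main}

\emph{The symmetric function notation is recalled in Section~\ref{sec:SF}.}

\medskip

We call a symmetric function \emph{Schur positive} if its Schur coefficients lie in $\NN[q,t]$. Fix $n,\ell\geq1$ and partitions $\lambda^1,\dots,\lambda^\ell$ of sizes $d_1,\dots,d_\ell\geq1$, and set
\[
f\coloneqq s_{\lambda^1}\cdots s_{\lambda^\ell},\qquad d\coloneqq d_1+\dots+d_\ell,\qquad g\coloneqq\gcd(n,d_1,\dots,d_\ell).
\]

\begin{theorem}\label{thm:main}
For every $b\in\{n,d_1,\dots,d_\ell\}$, the symmetric function
\[
\frac{[g]_q[b]_t}{[n]_q[n]_t}\,\Delta_f\,\omega(p_n)
\]
is Schur positive.
\end{theorem}

\begin{theorem}\label{thm:coprime}
If $g=1$, then $\frac{1}{[n]_q[n]_t}\Delta_f\omega(p_n)$ is a finite sum of products $s_\nu(q,t)\,s_\mu[X]$.
\end{theorem}

Since $\Delta_f\omega(p_n)$ is symmetric in $q$ and $t$, the two parameters may be exchanged in Theorem~\ref{thm:main}. Multiplying by $[n]_q/[g]_q\in\NN[q]$ we recover the normalization of \eqref{eq:square}.

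\begin{corollary}
For all partitions $\nu$ and $\lambda\neq\varnothing$, the symmetric functions
\[
\Delta_{s_\lambda}\omega(p_n)\qquad\text{and}\qquad\frac{[\,|\lambda|\,]_t}{[n]_t}\Delta_{s_\nu}\Delta_{s_\lambda}\omega(p_n)
\]
are Schur positive.
\end{corollary}

\begin{example}
We have $\Delta_{e_2}\omega(p_3)=[3]_q[3]_t\,(s_{21}+(q+t)s_{111})$. Also, $\Delta_{e_1}\omega(p_n)=[n]_q[n]_te_n$. So the special case $f=s_\nu s_1$ of Theorem~\ref{thm:coprime} is the Schur positivity of $\Delta_{s_\nu}e_n$, conjectured in \cite{BGHT}.
\end{example}

The next proposition explains the role of $g$.

\begin{proposition}\label{prop:sharp}
Fix $n,d_1,\dots,d_\ell$ and $c\in\mathbb{Q}[q,t]$. Then $\frac{c}{[n]_q[n]_t}\Delta_f\omega(p_n)$ has polynomial Schur coefficients for all choices of $\lambda^l\vdash d_l$ if and only if $[g]_q[g]_t$ divides $c$.
\end{proposition}

\begin{proof}
The polynomial $[g]_t$ is a $\mathbb{Q}[t]$-linear combination of $[n]_t,[d_1]_t,\dots,[d_\ell]_t$, so sufficiency follows from Theorem~\ref{thm:main}.

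Conversely, suppose that $[g]_q[g]_t\nmid c$. By symmetry we may assume $c(\zeta,t)\neq0$ for a $g$-th root of unity $\zeta\neq1$. As $p_g^{d/g}$ is a linear combination of the allowed $f$, polynomiality would force $\Delta_{p_g}^{d/g}\omega(p_n)$ to vanish at $q=\zeta$. The matrix of $\Delta_{p_g}$ in the Schur basis has entries in $\mathbb{Z}[q,t]$ by \cite{BGHT}. Its determinant at $q=\zeta$ is $\prod_{\mu\vdash n}B_\mu(1,t^g)\neq0$, a contradiction.
\end{proof}

\section{Symmetric functions and the Hilbert scheme}\label{sec:SF}

\subsection{Notation}

We follow \cite[Section~4]{DIV}. Let $[n]\coloneqq\{1,\dots,n\}$, $[n]_q\coloneqq(1-q^n)/(1-q)$ and $M\coloneqq(1-q)(1-t)$. For a cell $c$ of a partition $\mu$ with arm $a$, leg $l$, co-arm $a'$ and co-leg $l'$, put $z_c\coloneqq q^{a'}t^{l'}$. Set
\[
B_\mu\coloneqq\sum_cz_c,\quad T_\mu\coloneqq\prod_cz_c,\quad \Pi_\mu\coloneqq\prod_{z_c\neq1}(1-z_c),\quad w_\mu\coloneqq\prod_c(q^a-t^{l+1})(t^l-q^{a+1}).
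\]
The Delta operators act on the modified Macdonald polynomials by $\Delta_f\widetilde H_\mu=f[B_\mu]\widetilde H_\mu$, and $\nabla=\Delta_{e_n}$ in degree $n$. We write $\ind(\cdot)$ for the indicator of a condition.

\subsection{Some known facts}

We need two identities recorded in \cite[Section~4.2]{DIV}. The first is
\begin{equation}\label{eq:pn}
\frac{\Delta_f\,\omega(p_n)}{(1-q^n)(1-t^n)}=\sum_{\mu\vdash n}\frac{\Pi_\mu f[B_\mu]}{w_\mu}\widetilde H_\mu .
\end{equation}
The second, for $\phi$ homogeneous of degree $n$, is
\begin{equation}\label{eq:eh}
\langle\Delta_{e_j}\phi,h_n\rangle=\langle \phi,e_jh_{n-j}\rangle .
\end{equation}

Let $X_n$ be the isospectral Hilbert scheme, with its projection $\pi$ to $(\CC^2)^n=\operatorname{Spec}\CC[x_1,y_1,\dots,x_n,y_n]$. Let $B$ be the pullback to $X_n$ of the tautological bundle on the Hilbert scheme of $n$ points in $\CC^2$. The parameters $q$ and $t$ record the degrees in $x$ and $y$. The following facts can be found in \cite[Section~3]{H01} and \cite[Sections~2--3]{H02}.

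\begin{enumerate}[(H1)]
\item $X_n$ is a normal Gorenstein variety of dimension $2n$. The map $\pi$ is projective and birational, and its fibre over a tuple with $m$ distinct points has dimension $n-m$. The bundle $B$ has rank $n$ and is globally generated, and $\det B$ is ample.
\item Where the points indexed by $I\subset[n]$ are distinct from the others, $X_n$ coincides with $X_{|I|}\times X_{n-|I|}$, and $B$ is the sum of the two tautological bundles. The variety $X_2$ is the blow-up of the diagonal.
\item $H^i(X_n,\cO)=0$ for $i>0$.
\item Let $V$ be a torus equivariant bundle on the Hilbert scheme, with character $V_\mu$ at the fixed point $\mu$. For instance, the tautological bundle has character $B_\mu$. Then
\[
\sum_i(-1)^i\Frob H^i(X_n,V)=\sum_{\mu\vdash n}\frac{T_\mu V_\mu}{w_\mu}\widetilde H_\mu ,
\]
where $\Frob$ is the bigraded Frobenius characteristic.
\end{enumerate}

\subsection{The modules $N$}

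In this subsection, in Section~\ref{sec:walks} and in the Appendix, $d\geq0$ is arbitrary and $k\geq0$ is an auxiliary integer. Only $k=0$ is used for the main theorems.

Let $S\coloneqq\CC[x_1,\dots,x_n]$ and $\Omega\coloneqq S\otimes\ext(\theta_1,\dots,\theta_n)$. Take further commuting variables $y_i$ and $\xi_{ci}$, for $i\in[n]$ and $c\in[d]$. The $\theta_i$ and the $\xi_{ci}$ have $(q,t)$-degree zero.

\begin{definition}
A \emph{walk} is a pair $\gamma=(a,\sigma)$ with $a\in\NN^n$ and $\sigma\colon[d]\to[n]$. We identify it with the monomial $y^a\prod_c\xi_{c,\sigma(c)}$, and we put $r_i\coloneqq|\sigma^{-1}(i)|$. Let $F\coloneqq\bigoplus_\gamma\Omega\gamma$. For $i\neq j$ consider the ideals
\[
J_{ij}\coloneqq(x_i-x_j,\ \theta_i-\theta_j),\qquad \mathfrak a_{ij}\coloneqq(y_i-y_j,\ \xi_{1i}+\xi_{1j},\dots,\xi_{di}+\xi_{dj}).
\]
Let $N_{ij}\subseteq F$ consist of the elements whose component with $r_i+r_j=r$ lies in $(J_{ij}+\mathfrak a_{ij})^{k+r}$, for every $r$. We set $N\coloneqq\bigcap_{i<j}N_{ij}$, which means $N=F$ if $n=1$.
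\end{definition}

The group $\Sym_n\times\Sym_d$ acts on $N$ by permuting indices. Each $y$-degree contains finitely many walks, and all finiteness arguments below are applied one $y$-degree at a time. Set
\[
\cE\coloneqq B^{\otimes d}\otimes\ext B^*\otimes(\det B)^{k}.
\]

\begin{proposition}\label{prop:sections}
We have $H^0(X_n,\cE)=N$ as bigraded modules, with $\ext^pB^*$ corresponding to $\theta$-degree $p$. For $k=0$ the identification is $\Sym_n\times\Sym_d$-equivariant. If $n\leq2$, then $\cE$ has no higher cohomology.
\end{proposition}

\begin{proof}
Where the $n$ points are distinct, $B$ has a basis of idempotents. Call it $\xi_{c1},\dots,\xi_{cn}$ in the $c$-th tensor factor, call the dual basis $\theta_1,\dots,\theta_n$, and use it to trivialize $\det B$. The diagonals have codimension $2$ in $(\CC^2)^n$, so the sections of $\cE$ over this locus form $F$.

By (H1), such a section extends to $X_n$ if and only if it extends across each divisor $E$ on which only two points $i,j$ collide. By (H2), near $E$ the variety $X_n$ is the blow-up of $\mathfrak b=(x_i-x_j,y_i-y_j)$, and $\det B=\cO(-E)$. The relevant summands of $B$ and $B^*$ are
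\[
\cO\,(\xi_{ci}+\xi_{cj})\oplus\cO(-E)(\xi_{ci}-\xi_{cj})\qquad\text{and}\qquad\cO\,(\theta_i+\theta_j)\oplus\cO(E)(\theta_i-\theta_j).
\]
For $m\geq-1$ the sheaf $\cO(-mE)$ has direct image $\mathfrak b^{\max(m,0)}$ and no higher direct images. This gives the last assertion. It also gives the condition for extending: the coefficient of a monomial with $r_i+r_j=r$, having $e$ factors among $\theta_i-\theta_j$ and the $\xi_{ci}+\xi_{cj}$, must lie in $\mathfrak b^{\max(k+r-e,0)}$. This is the definition of $N_{ij}$.
\end{proof}

\section{Walks and leading terms}\label{sec:walks}

We picture a walk as $n$ particles on a line, where particle $\sigma(c)$ moves up one unit at time $c$. For $0\leq c\leq d$, the \emph{level} and the \emph{height} of particle $i$ at time $c$ are
\[
a_i^{(c)}\coloneqq a_i+|\sigma^{-1}(i)\cap[c]|,\qquad\rho_i^{(c)}\coloneqq a_i^{(c)}+i/n.
\]
We abbreviate $\rho_i\coloneqq\rho_i^{(0)}$. Two heights of different particles never differ by an integer.

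\begin{definition}
Fix $i\neq j$, and put $\delta_c\coloneqq\rho_i^{(c)}-\rho_j^{(c)}$ and $m_c\coloneqq\lfloor|\delta_c|\rfloor$. A move of $i$ or $j$ is \emph{inward} if it is made by the one that is currently lower, and \emph{outward} otherwise. Set
\begin{align*}
o_{ij}(\gamma)&\coloneqq m_0+\#\{\text{outward moves}\},\\
Q_{ij}(\gamma)&\coloneqq\max(0,\,k+r_i+r_j-o_{ij}(\gamma))=\max(0,\,k+\#\{\text{inward moves}\}-m_0).
\end{align*}
An \emph{$ij$-fibre} is the set of walks with given $|a|$, and given $a_l$ and $\sigma^{-1}(l)$ for all $l\neq i,j$. We write $\gamma'\preceq_{ij}\gamma$ if the two walks lie in one $ij$-fibre and $m_c(\gamma')\leq m_c(\gamma)$ for all $c$. Let $\preceq$ be the transitive relation generated by all the $\preceq_{ij}$.
\end{definition}

On a fibre, $\rho_i^{(c)}+\rho_j^{(c)}$ is constant and $\delta_c$ is constant modulo $2$, so $m_c$ determines $\delta_c$. Hence $\sum_c\|\rho^{(c)}\|^2$ strictly decreases as we go down, and $\preceq$ is a partial order. Moreover $|a_i^{(c)}-a_j^{(c)}|$ weakly decreases along $\preceq_{ij}$, which gives the following remark.

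\begin{remark}\label{rmk:down}
As we go down in $\preceq$, the minimum of $a^{(c)}$ weakly increases. The norm $\|a^{(c)}\|$ weakly decreases, and it stays constant only if the entries of $a^{(c)}$ are permuted.
\end{remark}

For an $ij$-fibre $\Phi$, let $V$ be its $\CC$-span, and let $V^e\coloneqq V\cap\mathfrak a_{ij}^e$.

\begin{lemma}\label{lem:two}
The space $V$ has a basis $\{v_\gamma\}_{\gamma\in\Phi}$ such that $v_\gamma-\gamma$ is a combination of walks $\gamma'\prec_{ij}\gamma$, and $V^e$ is spanned by the $v_\gamma$ with $o_{ij}(\gamma)\geq e$. Consequently
\begin{equation}\label{eq:Nij}
N_{ij}=\bigoplus_\gamma J_{ij}^{Q_{ij}(\gamma)}v_\gamma .
\end{equation}
\end{lemma}

\begin{proof}
We use a bracketing rule, as for Temperley--Lieb bases. An outward move raises $m_c$ by one. An inward move lowers it by one, unless it is $0$, in which case it stays $0$ and $\delta_c$ changes sign.

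Open $m_0$ brackets at time $0$, and one at each outward move. Close the latest open bracket at each move that lowers $m_c$. Altogether $o_{ij}(\gamma)$ brackets are opened, and $m_c$ of them are open at time $c$. The sign of $\delta_c$ does not change while a bracket is open.

To a bracket opened at time $0$ attach the $y$-variable of the upper particle, whose level is at least $m_0$. To a bracket opened at time $c>0$ attach $\xi_{c,\sigma(c)}$. If the bracket is closed at time $c'$, multiply by $\xi_{c',\sigma(c')}$. We get one monomial $u$ for each bracket, and their product divides $\gamma$.

Let $*$ be the involution $y_i\leftrightarrow y_j$, $\xi_{ci}\leftrightarrow-\xi_{cj}$. It is the identity modulo $\mathfrak a_{ij}$. Define $v_\gamma$ by replacing each factor $u$ of $\gamma$ with $u-u^*$, so that $v_\gamma\in V^{o_{ij}(\gamma)}$. Replacing $u$ with $u^*$ subtracts $2\operatorname{sign}(\delta_c)$ from $\delta_c$ exactly at the times when its bracket is open. Since $m_c\leq|\delta_c|$, any nonempty set of such replacements gives a walk $\gamma'\prec_{ij}\gamma$. So the $v_\gamma$ are unitriangular, and they form a basis.

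Let $A=a_i+a_j$ and $r=r_i+r_j$. As $a_i$ runs from $0$ to $A$, the number $m_0$ takes each value $0,\dots,A$ once. Each move can be chosen freely to be inward or outward. Therefore
\[
\sum_{\gamma\in\Phi}z^{o_{ij}(\gamma)}=[A+1]_z(1+z)^r=\sum_ez^e\dim V^e/V^{e+1},
\]
where the second equality is clear in the coordinates $y_i\pm y_j$, $\xi_{ci}\pm\xi_{cj}$. This proves the claim about $V^e$. Finally, $N_{ij}$ is the direct sum over the fibres of $\sum_eJ_{ij}^{\max(k+r-e,0)}V^e$, which gives \eqref{eq:Nij}.
\end{proof}

Call a function on $\Phi$ \emph{affine} if it is a linear combination of $1$, $a_i$ and the $\ind(\sigma(c)=i)$. Functions on walks act on $F$ diagonally.

\begin{lemma}\label{lem:affine}
If $\phi$ is affine and $u\in J_{ij}$, then $u\phi$ maps $J_{ij}^{Q_{ij}(\gamma)}v_\gamma$ into $\bigoplus_{\gamma'\preceq_{ij}\gamma}J_{ij}^{Q_{ij}(\gamma')}v_{\gamma'}$.
\end{lemma}

\begin{proof}
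The functions $a_i$ and $\ind(\sigma(c)=i)$ act as the derivations $y_i\partial_{y_i}$ and $\xi_{ci}\partial_{\xi_{ci}}$, so $\phi V^e\subseteq V^{e-1}$. Thus $\phi v_\gamma$ is a combination of $v_{\gamma'}$ with $\gamma'\preceq_{ij}\gamma$ and $Q_{ij}(\gamma')\leq Q_{ij}(\gamma)+1$.
\end{proof}

By \eqref{eq:Nij}, if $\gamma$ is maximal among the walks occurring in an element of $N$, then its coefficient lies in
\[
L_\gamma\coloneqq\bigcap_{i<j}J_{ij}^{Q_{ij}(\gamma)}\subseteq\Omega .
\]
To describe $L_\gamma$, let $A_i\coloneqq\{j\mid\rho_j<\rho_i<\rho_j+r_j+k\}$ and $\alpha_i\coloneqq|A_i|$. The $\alpha_i$ play the role of the schedule numbers in \cite{Ser}. Set
\[
P_\gamma\coloneqq\prod_{i<j}(x_i-x_j)^{Q_{ij}},\qquad\vartheta_i\coloneqq\sum_{j\in A_i\cup\{i\}}\frac{\theta_j}{\prod_{l\in(A_i\cup\{i\})\setminus\{j\}}(x_j-x_l)},\qquad W_\gamma\coloneqq\bigoplus_{i=1}^nS\vartheta_i .
\]
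The next lemma is a form of the well-known freeness of chordal graphic arrangements.

\begin{lemma}\label{lem:chordal}
We have $Q_{ij}>0$ if and only if $j\in A_i$ or $i\in A_j$. At a height one prime $\mathfrak p$ of $S$, the module $(W_\gamma)_{\mathfrak p}$ is spanned by the $\theta_l$, together with $(\theta_i-\theta_j)/(x_i-x_j)$ if $\mathfrak p=(x_i-x_j)$ and $Q_{ij}>0$. Moreover $L_\gamma=P_\gamma\ext W_\gamma$. In particular $L_\gamma$ is $S$-free, and if $u$ records the $\theta$-degree, its Hilbert series is
\begin{equation}\label{eq:hilbL}
(1-q)^{-n}\,q^{\sum_{i<j}Q_{ij}}\prod_{i=1}^n(1+uq^{-\alpha_i}).
\end{equation}
\end{lemma}

\begin{proof}
Say $\rho_j<\rho_i$. Then $j\in A_i$ means $m_0<r_j+k$. If $r_j\leq m_0$, particle $j$ stays below $i$, and there are exactly $r_j$ inward moves. If $r_j>m_0$, its first $m_0+1$ moves are inward. In both cases the first claim follows.

Join $i$ and $j$ by an edge when $Q_{ij}>0$. Each $A_i\cup\{i\}$ is a clique, because $j,l\in A_i$ and $\rho_j<\rho_l$ imply $j\in A_l$. Let $W'$ be the $S_{\mathfrak p}$-lattice described in the statement. The poles of $\vartheta_l$ are simple and lie along edges $x_i=x_j$, with opposite residues on $\theta_i$ and $\theta_j$. So $\vartheta_l\in W'$. By triangularity with respect to the heights,
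\[
\vartheta_1\cdots\vartheta_n=\pm\,\theta_1\cdots\theta_n\Big/\prod_{\text{edges}}(x_i-x_j),
\]
which generates $\ext^nW'$. Hence the $\vartheta_l$ form a basis of $W'$.

For $Q>0$ the ideal $J_{ij}^Q$ is generated by $(x_i-x_j)^Q$ and $(x_i-x_j)^{Q-1}(\theta_i-\theta_j)$, so $(L_\gamma)_{\mathfrak p}=P_\gamma\ext W'$. The module $L_\gamma$ is reflexive, being an intersection of free lattices. Reflexive lattices that agree in height one are equal.
\end{proof}

We postpone the proof of the following structure theorem to the Appendix. Part (a) is a form of the vanishing conjectured by Haiman for the dual of the Procesi bundle (cf.\ \cite{H02}).

\begin{theorem}\label{thm:structure}
For all $n\geq1$ and $d,k\geq0$:
\begin{enumerate}[(a)]
\item $H^i(X_n,\cE)=0$ for $i>0$;
\item for every walk $\gamma$ and every $u\in L_\gamma$, the module $N$ contains an element $u\gamma+\sum_{\gamma'\prec\gamma}u_{\gamma'}\gamma'$.
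\end{enumerate}
\end{theorem}

\section{A Koszul complex}\label{sec:koszul}

We now prove Theorem~\ref{thm:main}. Take $k=0$, and split $[d]$ into consecutive intervals $D_1,\dots,D_\ell$ of sizes $d_1,\dots,d_\ell$. Let $G\subseteq\Sym_d$ be the corresponding Young subgroup. For a bigraded $\Sym_n\times G$-module, let $\Frob_f$ be the Frobenius characteristic of the multiplicity space of the irreducible $G$-module indexed by $(\lambda^1,\dots,\lambda^\ell)$.

Only differences of the $\theta_i$ enter the definition of $N$. So $N=K\oplus\bar\theta K$, where $\bar\theta\coloneqq\sum_i\theta_i$ and $K$ consists of the elements involving only the $\theta_i-\theta_j$. Write $K=\bigoplus_{p=0}^{n-1}K^p$ according to the $\theta$-degree, and put
\[
\chi_f(N)\coloneqq\sum_{p=0}^{n-1}(-1)^{n-1-p}\Frob_fK^p .
\]
We use the same notation for the subquotients of $N$ below, which split in the same way.

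\begin{lemma}\label{lem:euler}
We have $\chi_f(N)=\dfrac{\Delta_f\,\omega(p_n)}{(1-q^n)(1-t^n)}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:sections}, Theorem~\ref{thm:structure}(a), Schur--Weyl duality and (H4),
\[
(1-u)\sum_p(-u)^p\Frob_fK^p=\sum_{\mu\vdash n}\frac{f[B_\mu]\prod_{c\in\mu}(z_c-u)}{w_\mu}\widetilde H_\mu .
\]
Divide by $1-u$, set $u=1$, and compare with \eqref{eq:pn}.
\end{proof}

\begin{definition}
A \emph{class} is the set of walks for which $a$ and $a^{(d_1)}$ have prescribed multisets of entries. For an order ideal $\cA$ of $\preceq$, we set $N_\cA\coloneqq N\cap\bigoplus_{\gamma\in\cA}\Omega\gamma$.
\end{definition}

Classes are finite, and they are stable under $\Sym_n\times G$. Let $\cA\subset\cA'$ be order ideals that are unions of classes, such that $\nu=\cA'\setminus\cA$ is a single class. We view
\[
N_\nu\coloneqq N_{\cA'}/N_\cA=K_\nu\oplus\bar\theta K_\nu
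\]
inside $\bigoplus_{\gamma\in\nu}\Omega\gamma$ by projection. By Theorem~\ref{thm:structure}(b), a linear extension of $\preceq$ filters $N_\nu$ with quotients $L_\gamma$, for $\gamma\in\nu$. In particular $N_\nu$ and $K_\nu$ are $S$-free.

\begin{proposition}\label{prop:class}
The symmetric function $(1-q^g)\chi_f(N_\nu)$ is Schur positive. It is zero if $\max a-\min a>d$ on $\nu$.
\end{proposition}

To prove this we construct a differential. As $d_1\geq1$, we can fix an integer $h$ such that
\[
C=C(\gamma)\coloneqq\{i\mid a_i\leq h<a_i^{(d_1)}\}
\]
is nonempty for $\gamma\in\nu$. Indeed
\begin{equation}\label{eq:C}
\ind(i\in C)=\ind(a_i\leq h)-\ind(a_i^{(d_1)}\leq h),
\end{equation}
so $|C|$ is constant on $\nu$. If $i,j\in C$, then $\rho_i\leq h+1<\rho_j+r_j$. Hence $Q_{ij}>0$ for distinct $i,j\in C$, by Lemma~\ref{lem:chordal}.

Choose $\beta_0,\dots,\beta_\ell\in\CC$ linearly independent over $\mathbb Q$, and a new variable $z$ of the same degree as the $x_i$. For $\gamma\in\nu$ set
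\begin{gather*}
\eta_i\coloneqq\beta_0\Big(\ind(i\in C)-\frac{|C|}n\Big)+\sum_{l=1}^\ell\beta_l\Big(|\sigma^{-1}(i)\cap D_l|-\frac{d_l}n\Big),\\
\psi_0(\gamma)\coloneqq\sum_{i=1}^n\eta_i\theta_i,\qquad\psi_1(\gamma)\coloneqq\sum_{i\in C}\theta_i\prod_{j\in C\setminus\{i\}}\frac{z-x_j}{x_i-x_j}-\frac{\bar\theta}n .
\end{gather*}
Let $\psi_0$ and $\psi_1$ act on the coefficient of $\gamma$ by left multiplication by these forms. They have $(q,t)$-degree zero and commute with $\Sym_n\times G$, and any linear combination of them squares to zero. In both forms the coefficients of the $\theta_i$ add up to zero; for $\psi_1$ this is Lagrange interpolation. So they involve only differences of the $\theta_i$.

\begin{lemma}\label{lem:preserve}
The operators $\psi_0$ and $\psi_1$ preserve $N_\nu[z]$.
\end{lemma}

\begin{proof}
Since $N_\nu$ is free, we may localize at a height one prime $\mathfrak p$ of $S$. There is nothing to check unless $\mathfrak p=(x_i-x_j)$. In that case, by \eqref{eq:Nij}, $(N_\nu)_{\mathfrak p}$ is the localization of $\bigoplus_{\gamma\in\nu}J_{ij}^{Q_{ij}(\gamma)}\bar v_\gamma$, where $\bar v_\gamma$ is the projection of $v_\gamma$. So we may work on $\Phi\cap\nu$, for one $ij$-fibre $\Phi$.

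On $\Phi\cap\nu$, each of $a_i$ and $a_i^{(d_1)}$ takes at most two values. By \eqref{eq:C}, $\ind(i\in C)$ is therefore the restriction of an affine function, and so is $\eta_i$. The data $C\setminus\{i,j\}$, $|C\cap\{i,j\}|$, $\eta_i+\eta_j$ and $\eta_l$ for $l\neq i,j$ are constant. Thus $\psi_0$ is $\eta_i(\theta_i-\theta_j)$ plus a constant element of $\Omega$, and Lemma~\ref{lem:affine} applies. For $\psi_1$ there are three cases.
\begin{itemize}
\item If $|C\cap\{i,j\}|=0$, then $\psi_1$ is a constant element of $\Omega_{\mathfrak p}[z]$.
\item If $|C\cap\{i,j\}|=1$, then $\psi_1=\psi'+\ind(i\in C)(\psi''-\psi')$, where $\psi',\psi''\in\Omega_{\mathfrak p}[z]$ are exchanged by the transposition $(i\,j)$. Their difference lies in $(J_{ij})_{\mathfrak p}[z]$, and Lemma~\ref{lem:affine} applies again.
\item If $i,j\in C$, then $\psi_1$ is a constant element of $\Omega_{\mathfrak p}[z]+S_{\mathfrak p}[z]\frac{\theta_i-\theta_j}{x_i-x_j}$. Here $Q_{ij}>0$ on all of $\Phi\cap\nu$, and $\frac{\theta_i-\theta_j}{x_i-x_j}$ preserves $J_{ij}^Q$ for every $Q>0$.\qedhere
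\end{itemize}
\end{proof}

These operators are diagonal, so they preserve the filtration of $N_\nu[z]$ and act on each $L_\gamma[z]$. Applying them to $P_\gamma$ shows that $\psi_0(\gamma),\psi_1(\gamma)\in W_\gamma[z]$.

Let $\varpi(z)$ be the polynomial part of $z^g\prod_i(1-x_i/z)^{g/n}$, expanded at $z=\infty$. It is homogeneous, symmetric in the $x_i$, and monic of degree $g$ in $z$. Define
\[
R\coloneqq S[z]/(x_1+\dots+x_n,\ \varpi(z)).
\]
This ring is free over $S/(x_1+\dots+x_n)$ with basis $1,z,\dots,z^{g-1}$. So it is Cohen--Macaulay of dimension $n-1$.

\begin{lemma}\label{lem:nonvanishing}
Let $\gamma\in\nu$. For all sufficiently small $\varepsilon\neq0$, the section $\psi_0(\gamma)+\varepsilon\psi_1(\gamma)$ of the free module $W_\gamma\otimes_SR$ has no zero on $\operatorname{Spec}R\setminus\{0\}$.
\end{lemma}

\begin{proof}
Suppose not. The zero loci are cones, so there are nonzero $\varepsilon_m\to0$ and corresponding zeros $\mathbf p_m\in\operatorname{Spec}R\subset\CC^{n+1}$ of norm one. We may assume that they converge to a point $\mathbf p=(x,z)$. Then $\psi_0$ vanishes at $\mathbf p$.

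A \emph{cluster} is a maximal set $I\subseteq[n]$ on which the coordinates $x_i$ of $\mathbf p$ take a common value $x_I$. Let $\iota_I(\sum_iu_i\theta_i)\coloneqq\sum_{i\in I}u_i$. By Lemma~\ref{lem:chordal}, the functional $\iota_I$ on $W_\gamma$ has poles only along $x_i=x_j$ with $i\in I$ and $j\notin I$. So it is regular near $\mathbf p$.

It follows that the constant $\iota_I(\psi_0)=\sum_{i\in I}\eta_i$ is zero for every cluster $I$. By the independence of the $\beta_l$,
\begin{equation}\label{eq:balanced}
|I\cap C|=\frac{|C|\,|I|}n>0\qquad\text{and}\qquad\frac{d_l|I|}n\in\mathbb Z\quad\text{for all }l.
\end{equation}
Hence $g|I|/n$ is an integer for every cluster, and at the point $x$ we have $\varpi(z)=\prod_I(z-x_I)^{g|I|/n}$. So $z=x_I$ for some cluster $I$.

For this $I$ and large $m$ we have $0=\iota_I(\psi_0+\varepsilon_m\psi_1)(\mathbf p_m)=\varepsilon_m\,\iota_I(\psi_1)(\mathbf p_m)$. Thus $\iota_I(\psi_1)$ vanishes at $\mathbf p$. On the other hand
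\[
\iota_I(\psi_1)=1-\frac{|I|}n-\sum_{i\in C\setminus I}\ \prod_{j\in C\setminus\{i\}}\frac{z-x_j}{x_i-x_j}.
\]
The last sum is $\prod_{j\in C\cap I}(z-x_j)$ times a function regular at $\mathbf p$, because the poles between two indices of $C\setminus I$ cancel by symmetry. As $C\cap I\neq\varnothing$, the sum vanishes at $\mathbf p$. Therefore $I=[n]$, and $x_1=\dots=x_n=z$. Since $\sum_ix_i=0$ we get $\mathbf p=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:class}]
Choose $\varepsilon$ as in Lemma~\ref{lem:nonvanishing} for all $\gamma\in\nu$, and put $\psi=\psi_0+\varepsilon\psi_1$. The complex $(N_\nu\otimes_SR,\psi)$ is filtered by the Koszul complexes $(P_\gamma\ext W_\gamma\otimes_SR,\psi(\gamma))$, which are exact away from the origin. So its direct summand
\[
0\to K^0_\nu\otimes_SR\to K^1_\nu\otimes_SR\to\dots\to K_\nu^{n-1}\otimes_SR\to0
\]
has cohomology of finite length. This is a complex of graded free modules whose length $n-1$ is the depth of $R$. By the acyclicity lemma of Peskine and Szpiro \cite{PS}, such a complex is exact except at its last term.

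The cohomology at that term is a finite-dimensional bigraded $\Sym_n\times G$-module $\mathcal M_\nu$. Tensoring with $R$ multiplies characters by $(1-q)[g]_q=1-q^g$, so
\[
(1-q^g)\chi_f(N_\nu)=\Frob_f\mathcal M_\nu .
\]
This proves the positivity.

The initially lowest particle $i_0$ of a walk has $\alpha_{i_0}=0$. By \eqref{eq:hilbL}, each $\gamma$ contributes to the Hilbert series of $\mathcal M_\nu$ a multiple of $\prod_{i\neq i_0}(1-q^{-\alpha_i})$. If this product is nonzero, then $A_i\neq\varnothing$ for all $i\neq i_0$. Descending from the highest particle through these sets gives $\max\rho-\min\rho<\sum_jr_j=d$. Hence $\mathcal M_\nu=0$ when $\max a-\min a>d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cA\subset\cA'$ be any order ideals that are unions of classes, with $\min a$ bounded on $\cA'\setminus\cA$. Add the classes of $\cA'\setminus\cA$ to $\cA$ one at a time, in increasing order of $\|a\|^2+\|a^{(d_1)}\|^2$. By Remark~\ref{rmk:down} we get a chain of order ideals. By Proposition~\ref{prop:class} only finitely many steps contribute, and
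\begin{equation}\label{eq:difference}
(1-q^g)\big(\chi_f(N_{\cA'})-\chi_f(N_\cA)\big)\quad\text{is Schur positive.}
\end{equation}

Put $Y\coloneqq y_1\cdots y_n$. It is a nonzerodivisor modulo every power of $J_{ij}+\mathfrak a_{ij}$. So membership of an element of $F$ in $N$ can be tested after inverting $Y$.

For $b=n$, let $\cA'$ be the set of all walks and $\cA=\{\min a\geq1\}$. Then $N_\cA=YN$, and the expression in \eqref{eq:difference} is $(1-q^g)(1-t^n)\chi_f(N)$.

For the other values of $b$, reorder the factors of $f$ so that $b=d_1$. Take
\[
\cA=\{\min a\geq b\},\qquad\cA'=\{\min a^{(b)}\geq b\}.
\]
These are order ideals by Remark~\ref{rmk:down}, and $N_\cA=Y^bN$. Consider the substitution $\xi_{ci}\mapsto\xi_{ci}/y_i$ for $c\in D_1$. With $Y$ inverted, it is an automorphism preserving each $\mathfrak a_{ij}$, and it commutes with $\Sym_n\times G$. Followed by multiplication by $Y^b$, it maps the set of all walks bijectively onto $\cA'$. Hence it maps $N$ onto $N_{\cA'}$, raising the $y$-degree by $(n-1)b$. So the expression in \eqref{eq:difference} is $t^{(n-1)b}(1-q^g)(1-t^b)\chi_f(N)$.

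As $\chi_f(N)$ is a power series, in both cases $(1-q^g)(1-t^b)\chi_f(N)$ is Schur positive. Lemma~\ref{lem:euler} concludes the proof.
\end{proof}

\section{The coprime case}\label{sec:coprime}

When $g=1$ the differential can be defined on the whole of $N$, and it keeps the symmetry between $x$ and $y$.

\begin{proof}[Proof of Theorem~\ref{thm:coprime}]
Define $\psi_0$ on all walks as in Section~\ref{sec:koszul}, omitting the term with $\beta_0$. On each $ij$-fibre it is $\eta_i(\theta_i-\theta_j)$ plus a constant, with $\eta_i$ affine. So it preserves $N$ by Lemma~\ref{lem:affine}. It is $\CC[x,y]$-linear, and it commutes with $\Sym_n\times G$ and with the action of $GL_2$ on the pairs $(x_i,y_i)$.

Here $R=S/(\bar x)$, where $\bar x\coloneqq\sum_ix_i$. If $\psi_0(\gamma)\in W_\gamma$ vanishes at a point $x$, then every cluster $I$ of $x$ satisfies the integrality condition in \eqref{eq:balanced}. As $g=1$, this forces $I=[n]$. The proof of Proposition~\ref{prop:class} now applies to each $y$-degree of $K\otimes_SR$. It shows that the cohomology of $\psi_0$ is concentrated in $\theta$-degree $n-1$.

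Let $\bar K\subset K$ consist of the elements involving only differences of the $x_i$ and of the $y_i$, and let $\bar y\coloneqq\sum_iy_i$. Then $K=\bar K\otimes\CC[\bar x,\bar y]$ as complexes. So $\bar K$ also has only top cohomology, and by Lemma~\ref{lem:euler}
\[
\Frob_fH^{n-1}(\bar K,\psi_0)=M\chi_f(N)=\frac{\Delta_f\,\omega(p_n)}{[n]_q[n]_t}.
\]
The left-hand side is the character of a polynomial $GL_2\times\Sym_n$-module. It has nonnegative coefficients, and its product with $[n]_t$ is a polynomial by Theorem~\ref{thm:main}. So the module is finite-dimensional.
\end{proof}

\section{The Schr\"oder case}\label{sec:schroeder}

Let $m\geq0$, $n>k\geq0$ and $n\geq j\geq0$. Denote by $\SQE_{q,t}(m,n)^{\ast k,\circ j}$ the $(\mathsf{dinv},\mathsf{area})$-enumerator of square paths of size $m+n$ ending east, with $m$ zero valleys, $k$ decorated rises and $j$ decorated peaks. The main theorem of \cite[Section~7]{DIV} is
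\begin{equation}\label{eq:schroeder}
\SQE_{q,t}(m,n)^{\ast k,\circ j}=\frac{[n-k]_t}{[n]_t}\langle\Delta_{h_m}\Delta_{e_{n-k}}\omega(p_n),e_{n-j}h_j\rangle .
\end{equation}
Our results factor these polynomials positively.

\begin{corollary}
Let $g=\gcd(m,n,k,j)$. Then
\[
\frac{[g]_q}{[n]_q}\SQE_{q,t}(m,n)^{\ast k,\circ j}\in\NN[q,t]\qquad\text{and}\qquad\frac{[g]_t}{[n-k]_t}\SQE_{q,t}(m,n)^{\ast k,\circ j}\in\NN[q,t].
\]
If $g=1$, then $\SQE_{q,t}(m,n)^{\ast k,\circ j}$ is $[n]_q[n-k]_t$ times a sum of Schur polynomials $s_\nu(q,t)$. In particular each homogeneous component of the quotient is symmetric and unimodal.
\end{corollary}

\begin{proof}
By \eqref{eq:eh}, the scalar product in \eqref{eq:schroeder} is the coefficient of $s_n$ in $\Delta_f\omega(p_n)$, where $f=h_me_{n-k}e_{n-j}$. Discard the factors of $f$ of degree zero. Theorem~\ref{thm:main} with $b=n-k$ gives the first claim. With $b=n$ and $q,t$ exchanged it gives the second. The last claim is Theorem~\ref{thm:coprime}.
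\end{proof}

\section{Open problems}\label{sec:open}

In view of Proposition~\ref{prop:sharp}, the best possible form of Theorem~\ref{thm:main} would be the following.

\begin{conjecture}
The symmetric function $\frac{[g]_q[g]_t}{[n]_q[n]_t}\Delta_f\omega(p_n)$ is always Schur positive.
\end{conjecture}

We have proved that it is a polynomial. We have proved its positivity when $g\in\{1,n,d_1,\dots,d_\ell\}$, hence for every $f$ when $n$ is prime. The first case not covered is $n=4$ and $f=s_\lambda$ with $\lambda\vdash6$. It would also be interesting to have a lattice path interpretation of the quotients in Theorem~\ref{thm:coprime}.

\section*{Appendix: proof of the structure theorem}

We prove Theorem~\ref{thm:structure} by induction on $n$, for all $d$ and $k$ at once. For $n\leq2$ it follows from Proposition~\ref{prop:sections} and \eqref{eq:Nij}. Let $n\geq3$.

\medskip

\textbf{The strategy.} We show that any failure is supported on the small diagonal and has a definite sign. It is then detected by a single number, which we compute to be zero.

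Choose a linear extension $\leq$ of $\preceq$ in each $y$-degree. Let $\gr_\gamma N\subseteq L_\gamma$ be the module of coefficients of $\gamma$ in elements of $N_{\leq\gamma}$. Ignoring the $\theta$-degree, set
\[
U_{n,d}\coloneqq\sum_\gamma t^{|a|}\Hilb L_\gamma,\qquad Z_{n,d}\coloneqq\sum_i(-1)^i\Hilb H^i(X_n,\cE).
\]
Statement (b) holds in a given $y$-degree if and only if $\Hilb N$ and $U_{n,d}$ agree in that degree. Indeed, if they agree, then $\gr_\gamma N=L_\gamma$ for every linear extension, including one that starts with the order ideal generated by $\gamma$. The converse is clear.

\medskip

\textbf{The leading terms.} Let $\varnothing\neq I\subsetneq[n]$. A walk $\gamma$ restricts to walks $\gamma_1$ on $I$ and $\gamma_2$ on its complement, and $L_\gamma\subseteq L_{\gamma_1}\otimes L_{\gamma_2}$. Multiply elements provided by (b) for $\gamma_1$ and $\gamma_2$, and then multiply by a high power of $\prod_{i\in I,\,j\notin I}(x_i-x_j)$. The result lies in $N$ and involves only walks $\preceq\gamma$. As $I$ is arbitrary, $L_\gamma/\gr_\gamma N$ is supported on the line $x_1=\dots=x_n$. Both modules are defined using only differences of the $x_i$, so the quotient is $\CC[\bar x]$ tensored with a finite-dimensional space.

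Let $O\subset\CC^n$ be the complement of this line, so that $H^i(O,\cO)=0$ for $0<i<n-2$. Suppose $n\geq4$. We argue as in Horrocks' splitting criterion. The sequence
\[
0\to N_{<\gamma}\to N_{\leq\gamma}\to L_\gamma\to0
\]
is exact on $O$. Its terms are reflexive, so they equal their sections over $O$. By induction along $\leq$, the module $N_{<\gamma}$ is free, and thus $H^1(O,N_{<\gamma})=0$. So the sequence is exact and $N_{\leq\gamma}$ is free. Hence, for $n\geq4$, statement (b) holds and $N$ is $S$-free.

\medskip

\textbf{The cohomology.} The canonical bundle of $X_n$ is $(\det B)^{-1}$, since this holds outside codimension two by (H2). By (H3) and Grothendieck duality it has no higher cohomology. As $\ext^pB^*=\ext^{n-p}B\otimes(\det B)^{-1}$, the bundle $\cE$ is a quotient of a sum of copies of $(\det B)^{-1}$. By (H1), $H^i$ vanishes on all coherent sheaves for $i\geq n$, so $H^{n-1}$ is right exact. Therefore $H^i(X_n,\cE)=0$ for $i\geq n-1$.

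By (H2), the K\"unneth formula and induction, the higher direct images of $\cE$ are supported on the small diagonal of $(\CC^2)^n$. By translation invariance, each higher cohomology group is $\CC[\bar x,\bar y]$ tensored with a finite-dimensional space.

Let $X'\coloneqq\pi^{-1}(O\times\CC^n)$. By (H1) its complement has codimension $n-1$ in the Cohen--Macaulay variety $X_n$. So for $i\leq n-2$ the restriction
\[
H^i(X_n,\cE)\to H^i(X',\cE)=H^i(O,N)
\]
is injective. If $0<i<n-2$, then $n\geq4$, so $N$ is free and the target vanishes. Only $H^{n-2}$ can survive, and
\begin{equation}\label{eq:defect}
U_{n,d}-Z_{n,d}=\sum_\gamma t^{|a|}\Hilb(L_\gamma/\gr_\gamma N)+(-1)^{n-1}\Hilb H^{n-2}(X_n,\cE).
\end{equation}
The first term is zero unless $n=3$, in which case both terms have the same sign. Hence
\[
(-1)^{n-1}(1-q)(U_{n,d}-Z_{n,d})=\sum_ec_e(q)\,t^e\qquad\text{with }c_e\in\NN[q^{\pm1}].
\]
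If (a) fails, then infinitely many $c_e$ are nonzero. The same is true if (b) fails. Indeed, every walk below $y_1\cdots y_n\gamma$ is divisible by $y_1\cdots y_n$, so a failure at $\gamma$ implies a failure at $y_1\cdots y_n\gamma$.

It is therefore enough to prove that
\begin{equation}\label{eq:goal}
(1-q)(1-t^n)(U_{n,d}-Z_{n,d})\ \text{ is a Laurent polynomial vanishing at }q=t=1,
\end{equation}
for then $\sum_ec_e(1)t^e$ stays bounded as $t\to1^-$.

\medskip

\textbf{The connected parts.} Put $\cU_n\coloneqq\sum_dU_{n,d}\tau^d/d!$. Define the connected parts $\cU_n^c$ by $\cU_n=\sum\prod_I\cU^c_{|I|}$, where the sum is over the set partitions of $[n]$ and $I$ runs over the blocks. Define $\cZ_n$ and $\cZ^c_n$ likewise. Write $U^c_{n,d}$ and $Z^c_{n,d}$ for the coefficients of $\tau^d/d!$. By induction $\cU_m=\cZ_m$ for $m<n$, so
\[
U_{n,d}-Z_{n,d}=U^c_{n,d}-Z^c_{n,d}.
\]

We compute $U^c_{n,d}$ by a Mayer expansion. By \eqref{eq:hilbL},
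\[
U_{n,d}=(1-q)^{-n}\sum_{a,\sigma}\ \sum_{\epsilon\in\{0,1\}^n}t^{|a|}\prod_{i<j}q^{\kappa_{ij}},\qquad\kappa_{ij}\coloneqq Q_{ij}-\epsilon_i\ind(j\in A_i)-\epsilon_j\ind(i\in A_j).
\]
The number $\kappa_{ij}\geq0$ depends only on $\epsilon_i$, $\epsilon_j$, $a_i-a_j$ and the subword of $\sigma$ in the letters $i,j$. It vanishes when $|a_i-a_j|$ is large. Expanding $q^{\kappa_{ij}}=1+(q^{\kappa_{ij}}-1)$ gives
\[
(1-t^n)U^c_{n,d}=(1-q)^{-n}\sum_{\sigma,\epsilon}\ \sum_{\min a=0}t^{|a|}\sum_{\Gamma}\prod_{ij\in\Gamma}(q^{\kappa_{ij}}-1),
\]
where $\Gamma$ runs over the connected graphs on $[n]$. This is a finite sum, and each $\Gamma$ has at least $n-1$ edges. So $(1-q)(1-t^n)U^c_{n,d}$ is a polynomial, and its value at $q=t=1$ is
\begin{equation}\label{eq:trees}
(-1)^{n-1}\sum_{\sigma,\epsilon}\ \sum_{\Gamma\text{ tree}}\ \prod_{ij\in\Gamma}\Sigma_{ij},\qquad\text{where }\Sigma_{ij}\coloneqq\sum_{a_i-a_j\in\mathbb Z}\kappa_{ij}.
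\end{equation}

We claim that
\begin{equation}\label{eq:Sigma}
\Sigma_{ij}=r_ir_j+(k+1)(r_i+r_j+k)-\epsilon_i(r_j+k)-\epsilon_j(r_i+k).
\end{equation}
For $k=0$, the number $Q_{ij}$ counts the inward moves that land above the initial height of the other particle: the inward moves that do not are those among the first $m_0$ moves of the initially lower particle. A given move of $i$ at time $c$ is counted when $\rho_j-1<\rho_i^{(c-1)}<\rho_j^{(c-1)}$. This happens for $1+|\sigma^{-1}(j)\cap[c-1]|$ values of $a_i-a_j$. Summing over the moves of $i$ and of $j$ gives $r_ir_j+r_i+r_j$. For any $k$, the condition $j\in A_i$ holds for $r_j+k$ values of $a_i-a_j$. So, by Lemma~\ref{lem:chordal}, passing from $k-1$ to $k$ increases $\sum Q_{ij}$ by $r_i+r_j+2k$. This proves \eqref{eq:Sigma}.

On the other side, (H4) gives
\begin{equation}\label{eq:Z}
\cZ_n=\sum_{\mu\vdash n}\frac{T_\mu\langle\widetilde H_\mu,p_1^n\rangle}{w_\mu}\prod_{c\in\mu}z_c^k(1+z_c^{-1})e^{\tau z_c}.
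\end{equation}
The cohomology groups are finitely generated $\CC[x,y]$-modules, so $M^nZ^c_{n,d}$ is a Laurent polynomial. By \eqref{eq:defect} and the computation above, each $t$-coefficient of $Z^c_{n,d}$ has at most a simple pole at $q=1$. Thus $(1-q)^{n-1}$ divides $M^nZ^c_{n,d}$. By the symmetry in $q$ and $t$, it follows that $MZ^c_{n,d}$ is a Laurent polynomial. This proves the first half of \eqref{eq:goal}.

\medskip

\textbf{The case $n\geq4$.} Fix $d$. By \eqref{eq:Sigma}, the value \eqref{eq:trees} is a polynomial in $k$. By \eqref{eq:Z}, $Z^c_{n,d}$ is a finite sum of $k$-th powers of monomials in $q,t$, with rational coefficients independent of $k$. Substitute $q=e^u$ and $t=e^{\sqrt2u}$, and take the constant term in $u$. This shows that the value of $(1-q)(1-t^n)Z^c_{n,d}$ at $q=t=1$ is also a polynomial in $k$.

For large $k$, Serre vanishing and \eqref{eq:defect} give $U_{n,d}=Z_{n,d}$. So the two polynomials coincide, and \eqref{eq:goal} holds for all $k\geq0$.

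\medskip

\textbf{The case $n=3$.} We compute both values. Put $v\coloneqq k+\tau$. Regard the $r_i$ as Poisson variables of mean $\tau$ and the $\epsilon_i$ as uniform on $\{0,1\}$, all independent. By \eqref{eq:trees}, the value of $(1-q)(1-t^3)\cU_3^c$ at $q=t=1$ is $24e^{3\tau}\,\mathbb E(\Sigma_{12}\Sigma_{13})$. By \eqref{eq:Sigma},
\[
\mathbb E(\Sigma_{12}\mid r_1,\epsilon_1)=v^2+\tau+\big(v+\tfrac12\big)(r_1-\tau)-v\big(\epsilon_1-\tfrac12\big).
\]
Therefore
\begin{equation}\label{eq:three}
\mathbb E(\Sigma_{12}\Sigma_{13})=(v^2+\tau)^2+\tau\big(v+\tfrac12\big)^2+\tfrac14v^2=v^4+3v^2\tau+v\tau+\tau^2+\tfrac14(v^2+\tau).
\end{equation}

We evaluate $\cZ_3^c=\cZ_3-3\cZ_2\cZ_1+2\cZ_1^3$ along $q=e^u$, $t=1/q$. There the numbers $M^{|\mu|}T_\mu\langle\widetilde H_\mu,p_1^{|\mu|}\rangle/w_\mu$, for $\mu=(1),(2),(1^2),(3),(2,1),(1^3)$, are
\[
1,\qquad\frac q{[2]_q},\qquad\frac1{[2]_q},\qquad\frac{q^3}{[2]_q[3]_q},\qquad\frac{2q}{[3]_q},\qquad\frac1{[2]_q[3]_q}.
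\]
With $G_j\coloneqq q^{jk}e^{\tau(q^j-1)}$, formula \eqref{eq:Z} becomes
\begin{equation}\label{eq:Zthree}
\frac{M^3\cZ_3^c}{8e^{3\tau}}=\beta E_1+(1-\beta)E_2-3E_3+2,\qquad\beta\coloneqq\frac{1+q^2}{2[3]_q}=\frac13+\frac{u^2}{18}+O(u^4),
\end{equation}
where, modulo $u^6$,
\begin{align*}
E_1&\coloneqq\tfrac12(G_1G_2+G_{-1}G_{-2})\equiv1+(9v^2+5\tau)\frac{u^2}2+(81v^4+270v^2\tau+108v\tau+75\tau^2+17\tau)\frac{u^4}{24},\\
E_2&\coloneqq G_1G_{-1}\equiv1+\tau u^2+(12\tau^2+2\tau)\frac{u^4}{24},\\
E_3&\coloneqq\tfrac12(G_1+G_{-1})\equiv1+(v^2+\tau)\frac{u^2}2+(v^4+6v^2\tau+4v\tau+3\tau^2+\tau)\frac{u^4}{24}.
\end{align*}
In \eqref{eq:Zthree} the terms of order $0$ and $2$ cancel, and the coefficient of $u^4$ is exactly \eqref{eq:three}. Since $M^2=u^4+O(u^6)$ and $(1-q)(1-t^3)=[3]_tM$, the value of $(1-q)(1-t^3)\cZ_3^c$ at $q=t=1$ is again $24e^{3\tau}$ times \eqref{eq:three}. So \eqref{eq:goal} holds for $n=3$, and Theorem~\ref{thm:structure} is proved.\qed

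\end{document}
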